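# A Lindemann–Weierstrass theorem for the Mandelbrot set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Green function of a complex polynomial as a function of both the point and the coefficients. We determine exactly when its holomorphic derivatives of positive order, taken at finitely many algebraic points, are algebraically independent. In particular, the logarithmic derivatives of all orders of the Riemann map of the complement of the Mandelbrot set, at distinct algebraic parameters, are algebraically independent. We deduce the Zariski density of the stretching ray through any algebraic polynomial whose critical points are simple, escaping and pairwise unrelated.

## Introduction

Let $\mathcal M$ be the Mandelbrot set. Douady and Hubbard [DH] proved that it is connected by constructing the conformal isomorphism
$$\Phi\colon \mathbb C\setminus\mathcal M\to\mathbb C\setminus\overline{\mathbb D},\qquad \Phi(c)=\varphi_c(c),$$
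where $\varphi_c$ is the Böttcher coordinate of $z^2+c$. The expansion of $\Phi$ at infinity has rational coefficients. This raises the problem of finding all algebraic relations between the values of $\Phi$ and of its derivatives at algebraic points. The same problem makes sense for the Böttcher coordinates of any family of polynomials.

Becker and Bergweiler [BB1] proved that individual values of Böttcher coordinates at algebraic points are transcendental, monomial and Chebyshev maps aside. Algebraic independence of values is discussed by Nguyen in [N1, §6]. Nguyen [N2] and Xie [X] later described the *multiplicative* relations between these values for polynomials of a common degree, and Ji, Xie and Zhang [JXZ] applied this work to Lyapunov exponents. See [S] for recent progress on the functional side.

Mahler's method gives algebraic independence for solutions of linear functional equations, either for one rational map and one point [T], or for several monomial maps and several points [AF]. To our knowledge, no algebraic independence statement involving two distinct parameters outside $\mathcal M$ has been published.

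We settle the question of algebraic independence for all logarithmic derivatives, in every degree.

**The Mandelbrot set.** Let $\mu_{\mathcal M}$ be the harmonic measure of $\mathcal M$. Since $\log|\Phi|$ is its potential, for $k\ge1$ we have
$$(\log\Phi)^{(k)}(c)=(-1)^{k-1}(k-1)!\int\frac{d\mu_{\mathcal M}(t)}{(c-t)^k}.$$

**Theorem A.** *Let $c_1,\dots,c_r$ be distinct algebraic numbers outside $\mathcal M$. Then the numbers*
$$\int\frac{d\mu_{\mathcal M}(t)}{(c_i-t)^k},\qquad 1\le i\le r,\quad k\ge1,$$
*are algebraically independent over $\mathbb Q$.*

Thus for every $m$, the $r(m+1)$ numbers $\Phi^{(k)}(c_i)$, $0\le k\le m$, generate a field of transcendence degree at least $rm$. We do not prove that the values $\Phi(c_i)$ themselves are algebraically independent.

The theorem also applies to pairs of complex conjugate parameters. It shows that the slopes of the external rays of $\mathcal M$ at distinct algebraic points of the upper half-plane are algebraically independent.

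**Escaping pairs.** Theorem A is a case of a statement about the universal family. Identify the space $\mathrm{Poly}_d$ of monic centered polynomials of degree $d\ge2$ with $\mathbb A^{d-1}$ by setting $P_\lambda(z)=z^d+\lambda_1z^{d-2}+\dots+\lambda_{d-1}$. The Green function
$$g(\lambda,z)=\lim_{n\to\infty}d^{-n}\log^+|P_\lambda^n(z)|$$
is pluriharmonic on the open set $\{g>0\}\subset\mathrm{Poly}_d\times\mathbb C$. There it is locally the real part of a holomorphic function $u$, unique up to a constant. For each non-zero $\alpha=(j,k)\in\mathbb N^{d-1}\times\mathbb N$, the Taylor coefficient
$$u_\alpha=\frac1{j!\,k!}\,\partial_\lambda^j\partial_z^k u$$
is therefore well defined on $\{g>0\}$. We write $u_z$ for $u_{0,1}$. It is the Cauchy transform of the equilibrium measure of $P_\lambda$.

A pair $(P,a)\in\mathrm{Poly}_d\times\mathbb C$ is *escaping* if $g(P,a)>0$, and *algebraic* if it is defined over $\overline{\mathbb Q}$. The point $a$ is *precritical* if its forward orbit, including $a$ itself, contains a critical point. The polynomial $P$ is *integrable* if it is affinely conjugate to $z^d$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. Two pairs $(P,a)$ and $(Q,b)$ are *related* if, for some $m,n\ge1$, the orbit of $(a,b)$ under $(P^m,Q^n)$ is not Zariski dense in $\mathbb A^2$.

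**Theorem B.** *Let $(P_1,a_1),\dots,(P_r,a_r)$ be escaping algebraic pairs of arbitrary degrees $d_1,\dots,d_r\ge2$. The following are equivalent:*

1. *the numbers $u_\alpha(P_i,a_i)$, for $1\le i\le r$ and $\alpha\ne0$, are algebraically independent over $\mathbb Q$;*
2. *the numbers $1,u_z(P_1,a_1),\dots,u_z(P_r,a_r)$ are linearly independent over $\overline{\mathbb Q}$;*
3. *no $P_i$ is integrable, no $a_i$ is precritical, and no two of the pairs are related.*

The difficult implication is (3)⇒(1). Its proof has three steps.

We first show that for a fixed non-integrable $P$, the functions $z\mapsto u_\alpha(P,z)$ are algebraically independent (Theorem 2.1). For derivatives in $z$ alone this is due to Becker and Bergweiler [BB2]. The new point is the treatment of the parameters. We linearize the relations using Kähler differentials, as in the work of Ax [A], and then show that the Maurer–Cartan equation propagates independence from order one to all orders. This use of formal vector fields is close in spirit to Casale's computation of the Malgrange groupoid of a rational map [C].

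We then pass from functions to numbers by a variant of Mahler's method (Proposition 3.1), with an auxiliary function of the kind used in [K, Ni, AF]. This step needs a Zariski dense supply of points. As in [N2, X], the supply comes from the work of Medvedev and Scanlon [MS] on invariant subvarieties.

**Stretching rays.** Branner and Hubbard [BH] attached to $P\in\mathrm{Poly}_d$ a real-analytic path $(P_s)_{s>0}$ of quasiconformally conjugate polynomials, with $P_1=P$. Along this path the Green function is multiplied by $s$ and external angles are unchanged. It is called the *stretching ray* through $P$.

**Theorem C.** *Let $P\in\mathrm{Poly}_d(\overline{\mathbb Q})$ have $d-1$ distinct critical points, all escaping and pairwise unrelated. Then:*

1. *the holomorphic partial derivatives of positive order of the Lyapunov exponent at $P$ are algebraically independent over $\mathbb Q$;*
2. *the stretching ray through $P$ is Zariski dense in $\mathrm{Poly}_d$.*

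Such polynomials are dense in the shift locus, see Remark 5.1.

**Open questions.** The derivatives of $\log\varphi$ satisfy linear functional equations, whereas $\varphi$ satisfies a non-linear one. Our method needs linearity, and it needs algebraic parameters. Two questions therefore remain.

- (Q1) Do the numbers in Theorem A stay algebraically independent after adjoining $\Phi(c_1),\dots,\Phi(c_r)$?
- (Q2) Does Theorem C (2) hold for polynomials with transcendental coefficients?

## Notations

- $\mathbb N=\{0,1,\dots\}$, and $\overline{\mathbb Q}\subset\mathbb C$ is the field of algebraic numbers.
- $h$ is the absolute logarithmic Weil height on affine space.
- $P^n$ is the $n$-th iterate of $P$.
- $\varepsilon=(\varepsilon_1,\dots,\varepsilon_{d-1})$, and $|\alpha|$ is the length of a multi-index $\alpha$.

## 1. Green functions and Böttcher coordinates

This section sets up the linear system satisfied by the Taylor coefficients, and records what relatedness implies.

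### 1.1. The functional equation

The Böttcher coordinate of $P_\lambda$ has an expansion $\varphi_\lambda(z)=z+\sum_{n\ge1}b_n(\lambda)z^{-n}$ with $b_n\in\mathbb Q[\lambda]$. It converges for large $|z|$, locally uniformly in $\lambda$, and there $g=\log|\varphi_\lambda|$; see [FG, §2.4]. Near infinity we may therefore take
$$u(\lambda,z)=\log z+\sum_{n\ge2}e_n(\lambda)z^{-n},\qquad e_n\in\mathbb Q[\lambda].\tag{1}$$
If $P$ is defined over a subfield $K$ of $\mathbb C$, each $u_\alpha(P,\cdot)$ is thus given near infinity by a convergent series in $K[[1/z]]$.

Fix $P=P_\lambda$, and put
$$U_z(\varepsilon,s)=\sum_{(j,k)\ne0}u_{j,k}(P,z)\,\varepsilon^js^k,\qquad \rho_z(\varepsilon,s)=P_{\lambda+\varepsilon}(z+s)-P(z).$$
The identity $g(\lambda,P_\lambda(z))=d\cdot g(\lambda,z)$ gives, for every escaping $z$,
$$d\cdot U_z(\varepsilon,s)=U_{P(z)}\big(\varepsilon,\rho_z(\varepsilon,s)\big).\tag{2}$$
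The coefficient of $s$ in this identity reads
$$d\cdot u_z(P,z)=P'(z)\,u_z(P,P(z)).\tag{3}$$

**Lemma 1.1.** *Let $P$ be defined over $K$. Fix $m\ge1$, and let $\mathbf u(z)$ be the column vector $(u_\alpha(P,z))_{1\le|\alpha|\le m}$. There is a square matrix $A$ with entries in $K[z]$ such that $\mathbf u(z)=A(z)\,\mathbf u(P(z))$. The matrix $A(z)$ is invertible whenever $P'(z)\neq0$.*

*Proof.* Take the matrix of $V\mapsto d^{-1}V(\varepsilon,\rho_z(\varepsilon,s))$, acting on $m$-jets without constant term. If $P'(z)\ne0$, then $(\varepsilon,s)\mapsto(\varepsilon,\rho_z(\varepsilon,s))$ is a formal automorphism. ∎

### 1.2. Related pairs

Replacing $a$ by one of its iterates does not change whether $(P,a)$ is related to another pair, since $P$ is a finite map.

**Lemma 1.2.** *Let $(P,a)$ and $(Q,b)$ be related escaping algebraic pairs.*

1. *There are $m,n\ge1$ with $\deg P^m=\deg Q^n$, and an irreducible curve $\Gamma\subset\mathbb A^2$ fixed by $(P^m,Q^n)$. This curve dominates both factors and contains a point $(P^p(a),Q^q(b))$.*
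2. *The numbers $u_z(P,a)$ and $u_z(Q,b)$ are linearly dependent over $\overline{\mathbb Q}$.*

*Proof.* Let $f=(P^m,Q^n)$ be as in the definition of relatedness. The Zariski closure of the orbit of $(a,b)$ has dimension one, is defined over $\overline{\mathbb Q}$, and is mapped into itself. After replacing $f$ by an iterate, we may assume that it fixes a one-dimensional component $\Gamma$, together with each branch of $\Gamma$ at infinity.

The curve $\Gamma$ contains a point $(P^p(a),Q^q(b))$, whose $f$-orbit $(x_k,y_k)$ tends to $(\infty,\infty)$. This orbit accumulates at a branch $\mathfrak c$ where the two coordinates $x,y$ have poles, of orders $\kappa,\kappa'\geq 1$. The identities $x\circ f=P^m(x)$ and $y\circ f=Q^n(y)$ show that the local degree of $f$ at $\mathfrak c$ equals both $\deg P^m$ and $\deg Q^n$. This proves (1), and shows that $\mathfrak c$ is superattracting.

On a small $f$-invariant neighborhood of $\mathfrak c$, the function $\kappa'\log|x|-\kappa\log|y|$ is bounded. Hence $\kappa' g(P,x)=\kappa\, g(Q,y)$ there. Differentiating along $\Gamma$ gives
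$$\kappa'\,u_z(P,x)\,dx=\kappa\,u_z(Q,y)\,dy.$$
At a point $(x_k,y_k)$ close to $\mathfrak c$, the slope $dy/dx$ is a non-zero algebraic number. So $u_z(P,x_k)$ and $u_z(Q,y_k)$ span the same line over $\overline{\mathbb Q}$. By (3), this line contains $u_z(P,a)$ and $u_z(Q,b)$. ∎

## 2. Independence of the Taylor coefficients as functions

Throughout this section $P\in\mathrm{Poly}_d(\mathbb C)$ is fixed and non-integrable. We view $u_\alpha=u_\alpha(P,\cdot)$ as an element of $\mathbb C((1/z))$.

**Theorem 2.1.** *The series $u_\alpha$, $\alpha\ne0$, are algebraically independent over $\mathbb C(z)$.*

We use the theorem of Becker and Bergweiler [BB2]: *the Böttcher coordinate of a non-integrable polynomial satisfies no algebraic differential equation over $\mathbb C(z)$.* Since $u_z=\varphi'/\varphi$, it implies that the series $u_{0,k}$, $k\ge1$, are algebraically independent over $\mathbb C(z)$.

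### 2.1. First-order deformations

Let $\sigma$ be the endomorphism $y\mapsto y\circ P$ of $\mathbb C((1/z))$.

**Lemma 2.2.** *If $y\ne0$ and $\sigma y=\kappa y$ with $\kappa\in\mathbb C$, then $\kappa=1$ and $y$ is constant.*

*Proof.* The map $\sigma$ multiplies the order at infinity by $d$. So $y$ has order $0$, and $\kappa=1$. The series $y-y(\infty)$ is then $\sigma$-invariant and has positive order, hence is zero. ∎

**Lemma 2.3.** *Let $\xi\in\mathbb C^{d-1}$ be non-zero, and let $\partial_\xi$ be the corresponding derivative in $\lambda$, evaluated at $P$. Then $w=\partial_\xi u/u_z$ is transcendental over $\mathbb C(z)$.*

*Proof.* Put $\dot P=\partial_\xi P_\lambda$, which is a non-zero polynomial. By (2) we have $d\cdot\partial_\xi u=\sigma(\partial_\xi u)+\dot P\,\sigma(u_z)$. Dividing by $\sigma(u_z)$ and using (3), we get
$$\sigma w=P'w-\dot P.\tag{4}$$

Suppose that $w$ is algebraic, with minimal polynomial $X^n-n\tilde wX^{n-1}+\cdots$ over $\mathbb C(z)$. By (4), $\sigma w$ also has degree $n$. Its minimal polynomial is thus obtained by applying $\sigma$ to that of $w$. Taking traces in (4) gives $\sigma\tilde w=P'\tilde w-\dot P$. Hence $y=(w-\tilde w)u_z$ satisfies $\sigma y=d\cdot y$. By Lemma 2.2 we have $y=0$, so $w=\tilde w$ is rational.

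By (4), the finite set $S$ of poles of $w$ in $\mathbb C$ satisfies $P^{-1}(S)\subset S$. As $P$ is not conjugate to $z^d$, this set is empty, and $w$ is a polynomial. But $w=O(1/z)$ by (1). So $w=0$, and (4) gives $\dot P=0$, a contradiction. ∎

### 2.2. The Maurer–Cartan form

Let $L$ be the field generated over $\mathbb C(z)$ by all the $u_\alpha$. It is stable under $\sigma$ by Lemma 1.1. Let $\Omega$ be the $L$-vector space of Kähler differentials of $L$ over $\mathbb C(z)$, and let $\delta$ denote the exterior derivative.

The elements $\delta u_\alpha$ span $\Omega$. As the characteristic is zero, Theorem 2.1 is equivalent to their linear independence. Since $\sigma$ preserves $\mathbb C(z)$, it acts on $\Omega$ by $\sigma(y\,\delta x)=\sigma(y)\,\delta(\sigma x)$.

We let $\sigma$ and $\delta$ act coefficientwise on power series, and write $U=U_z\in L[[\varepsilon,s]]$. As $u_z\ne0$, the substitution $(\varepsilon,s)\mapsto(\varepsilon,U)$ is invertible. So there is a unique series $\eta(\varepsilon,t)=\sum\eta_{j,k}\,\varepsilon^jt^k$ with coefficients in $\Omega$ such that
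$$\delta U(\varepsilon,s)=\eta\big(\varepsilon,U(\varepsilon,s)\big).\tag{5}$$
We have $\eta_{0,0}=0$. For each $m$, the families $(\eta_\alpha)$ and $(\delta u_\alpha)$, indexed by $1\le|\alpha|\le m$, differ by an invertible matrix over $L$. We must therefore prove that the $\eta_\alpha$, $\alpha\neq0$, are linearly independent over $L$.

**Lemma 2.4.** *We have $\sigma\eta_{j,k}=d^{1-k}\eta_{j,k}$ and $\delta\eta=-\eta\wedge\partial_t\eta$.*

*Proof.* Equation (2) reads $d\cdot U=(\sigma U)(\varepsilon,\rho_z)$, and $\delta$ kills the coefficients of $\rho_z$. Applying $\delta$ and using (5), we get
$$d\cdot\eta(\varepsilon,U)=(\sigma\delta U)(\varepsilon,\rho_z)=(\sigma\eta)\big(\varepsilon,(\sigma U)(\varepsilon,\rho_z)\big)=(\sigma\eta)(\varepsilon,d\cdot U).$$
This is the first formula. For the second, apply $\delta$ to (5):
$$0=(\delta\eta)(\varepsilon,U)+\delta U\wedge(\partial_t\eta)(\varepsilon,U)=(\delta\eta+\eta\wedge\partial_t\eta)(\varepsilon,U).\qquad∎$$

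For $k\ge0$, let $R_k$ be the space of finitely supported families $(\gamma_j)$ of complex numbers such that $\sum_j\gamma_j\eta_{j,k}=0$. Let $B_k\subset\mathbb C[[\varepsilon]]$ be its annihilator:
$$B_k=\Big\{\sum_j b_j\varepsilon^j\ :\ \sum_j\gamma_jb_j=0\ \text{ for all }\gamma\in R_k\Big\}.$$
Equivalently, $B_k$ consists of the series $\sum_j\theta(\eta_{j,k})\varepsilon^j$, where $\theta\colon\Omega\to\mathbb C$ is $\mathbb C$-linear.

**Lemma 2.5.** *The $L$-linear relations between the $\eta_{j,k}$ are spanned by the spaces $R_k$. Moreover, $B_0\cdot B_{k+1}\subset B_k$ for all $k\ge0$.*

*Proof.* The space of relations is spanned by those of minimal support. Take such a relation $\sum y_{j,k}\eta_{j,k}=0$, normalized by $y_{j_0,k_0}=1$. Its image under $\sigma$ is a relation with the same support, hence proportional to it. By Lemma 2.4, this means that $\sigma y_{j,k}=d^{k-k_0}y_{j,k}$. By Lemma 2.2, every non-zero $y_{j,k}$ is constant and has $k=k_0$. This proves the first assertion.

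Now let $b\in B_0$ and $b'\in B_{k+1}$. By the first assertion, there are $L$-linear forms $\theta,\theta'$ on $\Omega$ with $\theta(\eta)=b$ and $\theta'(\eta)=b't^{k+1}$. Lemma 2.4 gives
$$(\theta\wedge\theta')(\delta\eta)=-\theta(\eta)\,\partial_t\theta'(\eta)+\theta'(\eta)\,\partial_t\theta(\eta)=-(k+1)\,bb'\,t^k.$$
If $\gamma\in R_k$, then $\sum_j\gamma_j\,\delta\eta_{j,k}=0$, because the $\gamma_j$ are constants. Evaluating $\theta\wedge\theta'$ on this identity shows that $\gamma$ annihilates $bb'$. ∎

### 2.3. Proof of Theorem 2.1

Set $\varepsilon=0$ in (5). The families $(\eta_{0,k})_{1\le k\le m}$ and $(\delta u_{0,k})_{1\le k\le m}$ differ by an invertible matrix. By the theorem of Becker and Bergweiler, $\eta_{0,k}\ne0$ for all $k\ge1$. Hence for each $k\geq 1$, the space $B_k$ contains a series with constant term $1$.

Let $(e_i)$ be the standard basis of $\mathbb N^{d-1}$. The linear terms of (5) are
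$$\delta u_z=u_z\,\eta_{0,1},\qquad \delta u_{e_i,0}=\eta_{e_i,0}+u_{e_i,0}\,\eta_{0,1}.$$
Therefore $\sum_i\xi_i\eta_{e_i,0}=u_z\,\delta(\partial_\xi u/u_z)$ for all $\xi\in\mathbb C^{d-1}$. By Lemma 2.3, the elements $\eta_{e_i,0}$ are linearly independent over $\mathbb C$. As $\eta_{0,0}=0$, for each $i$ the space $B_0$ contains a series $\beta_i=\varepsilon_i+O(\|\varepsilon\|^2)$.

Let $(j,k)\ne0$, and choose $b\in B_{k+|j|}$ with constant term $1$. Applying Lemma 2.5 $|j|$ times, we find that $B_k$ contains
$$\beta_1^{j_1}\cdots\beta_{d-1}^{j_{d-1}}\,b=\varepsilon^j+O(\|\varepsilon\|^{|j|+1}).\tag{6}$$

Suppose that the $\eta_\alpha$, $\alpha\ne0$, are linearly dependent over $L$. By Lemma 2.5, there are $k$ and $\gamma\in R_k$ such that $\gamma_j\neq0$ for some $j$ with $(j,k)\ne0$. Take such a $j$ of maximal length. Pairing $\gamma$ with the series (6) gives $\gamma_j=0$, a contradiction. ∎

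## 3. A transcendence criterion

The next statement contains all the Diophantine analysis we need. No functional equation is involved.

**Proposition 3.1.** *Let $K\subset\mathbb C$ be a number field. Let $F=(F_1,\dots,F_m)$ be convergent series in $K[[Z_1,\dots,Z_r]]$ that are algebraically independent over $K(Z)$. Let $N_n\to\infty$ be real numbers, and let $(z_n)$ be a Zariski dense sequence in $K^r$ such that, for some $c>0$ and all large $n$,*
$$h(z_n)=O(N_n),\qquad \|z_n\|\le e^{-cN_n}.$$
*Let $Q_n\in K[X_1,\dots,X_m]$ be non-zero polynomials of bounded degree, whose coefficients have height $O(N_n)$. Then $Q_n(F(z_n))\ne0$ for infinitely many $n$.*

*Proof.* Assume that $Q_n(F(z_n))=0$ for all large $n$.

**1.** We first replace the $Q_n$ by a single polynomial. Consider the sets $\{n\ge n_0: S(z_n)\ne0\}$, where $n_0\in\mathbb N$ and $0\ne S\in K[Z]$. By Zariski density they have the finite intersection property. Choose an ultrafilter containing all of them, and say "almost all $n$" with respect to it.

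In the corresponding ultrapower of $\mathbb C$, which is a field, consider the tuples $z=(z_n)$ and $x=(F(z_n))$, and the tuple $q$ formed by the coefficients of the $Q_n$. The coordinates of $z$ are algebraically independent over $K$. Those of $x$ are algebraically dependent over $K(q)$.

Extract from $q$ a transcendence basis $y=(y_1,\dots,y_s)$, possibly empty, of $K(z,q)$ over $K(z)$. It is represented by points $y_n\in K^s$ of height $O(N_n)$. The field $K(z,y,x)$ has transcendence degree less than $r+s+m$ over $K$. We conclude that:

- any non-zero polynomial in $K[Z,Y]$ is non-zero at $(z_n,y_n)$ for almost all $n$;
- some non-zero $R\in K[Z,Y,X]$ satisfies $R(z_n,y_n,F(z_n))=0$ for almost all $n$.

Put $H(Z,Y)=R(Z,Y,F(Z))$. This is a polynomial in $Y$ whose coefficients are convergent series in $Z$. It is non-zero because the $F_i$ are algebraically independent. Let $b$ be its order in $Z$, and let $e$ bound its degree in each $Y_i$.

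**2.** We now build an auxiliary function. For a large integer $M$, consider
$$E=\sum_{l=0}^{M-1}S_l(Z,Y)\,H^l,$$
where each $S_l\in K[Z,Y]$ has degree less than $M$ in every variable. There are $M^{r+s+1}$ unknown coefficients. Requiring $E$ to have order at least $T$ in $Z$ imposes at most $T^r((e+1)M)^s$ linear conditions over $K$. So there is a solution with some $S_l\ne0$ for $T=\lfloor c_1M^{1+1/r}\rfloor$, where $c_1>0$ does not depend on $M$.

Let $v$ be the least index with $S_v\ne0$, and put $E'=\sum_{l\ge v}S_lH^{l-v}$. The order in $Z$ is a valuation and $E=H^vE'$. Hence $E'$ has order at least $T-bM$. For almost all $n$, we have
$$E'(z_n,y_n)=S_v(z_n,y_n)\in K\setminus\{0\}.$$

**3.** We estimate this number in two ways. The degree of $E'$ in $Y$ is $O(M)$, and $\log^+\|y_n\|=O(N_n)$. Therefore
$$\log|E'(z_n,y_n)|\le-c\,(T-bM)N_n+C_1MN_n+O_M(1).$$
On the other hand, Liouville's inequality gives
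$$\log|S_v(z_n,y_n)|\ge-[K:\mathbb Q]\,h\big(S_v(z_n,y_n)\big)\ge-C_2MN_n-O_M(1).$$
The constants $C_1,C_2$ depend on neither $M$ nor $n$. Dividing by $N_n$ and letting $n\to\infty$, we obtain $cT\le(cb+C_1+C_2)M$. This is false for large $M$. ∎

## 4. Proof of Theorems A and B

We first produce a Zariski dense sequence whose coordinates escape at comparable speeds. We then apply Proposition 3.1.

### 4.1. A Zariski dense sequence

We rely on the following result of Medvedev and Scanlon [MS]; see also [GN, Proposition 5.2]. Recall that the iterates of a non-integrable polynomial are non-integrable.

**Theorem 4.1.** *Let $f_1,\dots,f_r$ be non-integrable complex polynomials of degree at least $2$. Let $W\subsetneq\mathbb A^r$ be an irreducible subvariety fixed by $(f_1,\dots,f_r)$. Then either some coordinate is constant on $W$, or the projection of $W$ to some pair of coordinates is not dominant.*

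Let $(P_i,a_i)$ satisfy condition (3) of Theorem B. For $\nu\in\mathbb N^r$, write $f^\nu=(P_1^{\nu_1},\dots,P_r^{\nu_r})$ and $x(\nu)=f^\nu(a_1,\dots,a_r)$. Set
$$\nu(n)=\big(\lfloor n/\log d_1\rfloor,\dots,\lfloor n/\log d_r\rfloor\big),$$
so that $d_i^{\nu_i(n)}\asymp e^n$ for every $i$.

**Lemma 4.2.** *The sequence $x(\nu(n))$ is Zariski dense in $\mathbb A^r$.*

*Proof.* Let $V$ be its closure, and put $V'=\bigcup_{\omega\in\{0,1\}^r}f^\omega(V)$. The maps $f^\nu$ are finite, so $V'$ is closed and $\dim V'=\dim V$. Write $\mathbf 1=(1,\dots,1)$. Since $\nu(n+l)-\nu(n)-\nu(l)\in\{0,1\}^r$, we have $f^{\nu(l)+\mathbf 1}(V)\subset V'$ for all $l$.

Let $W$ be a component of $V$ of maximal dimension. Each $W_l=f^{\nu(l)+\mathbf 1}(W)$ is a component of $V'$. We can therefore find $l<l'$ such that $W_l=W_{l'}$ and all entries of $\mu=\nu(l')-\nu(l)$ are positive. Then $f^\mu(W_l)=W_l$. As $W$ contains a term of the sequence, there is $p\in\mathbb N^r$ such that $W_l$ contains $x(p+k\mu)$ for all $k\ge0$.

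No coordinate is constant on $W_l$, because the $a_i$ escape. Every projection to a pair of coordinates is dominant, because the pairs are unrelated. By Theorem 4.1, $W_l=\mathbb A^r$, so $\dim V=r$. ∎

### 4.2. Proof of Theorem B

The implication (1)⇒(2) is immediate.

Suppose that (3) fails. If $P_i$ is integrable, then in a suitable affine coordinate defined over $\overline{\mathbb Q}$, the function $u_z(P_i,\cdot)$ equals $1/z$ or $1/\sqrt{z^2-4}$. So $u_z(P_i,a_i)$ is algebraic. If $a_i$ is precritical, then $u_z(P_i,a_i)=0$ by equation (3). If two pairs are related, Lemma 1.2 gives a linear relation. This proves (2)⇒(3).

Assume now that condition (3) holds. Let $K$ be a number field over which all the pairs are defined, and fix $m\ge1$. Let $\mathbf u_i$ and $A_i$ be the vector and the matrix that Lemma 1.1 attaches to $P_i$. Suppose that
$$Q\big(\mathbf u_1(a_1),\dots,\mathbf u_r(a_r)\big)=0$$
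for some non-zero polynomial $Q$ with rational coefficients.

Iterating Lemma 1.1, we get
$$\mathbf u_i(a_i)=A_{i,n}\,\mathbf u_i\big(P_i^{\nu_i(n)}(a_i)\big),\qquad A_{i,n}=A_i(a_i)\,A_i(P_i(a_i))\cdots A_i\big(P_i^{\nu_i(n)-1}(a_i)\big).$$
The matrix $A_{i,n}$ is invertible, since $a_i$ is not precritical. As $h(P_i^k(a_i))=O(d_i^k)$, its entries have height $O\big(\sum_{k<\nu_i(n)}d_i^k\big)=O(e^n)$. The polynomials
$$Q_n(X_1,\dots,X_r)=Q(A_{1,n}X_1,\dots,A_{r,n}X_r),$$
in which each $X_i$ is a vector of variables, are therefore non-zero. They have bounded degree, and their coefficients have height $O(e^n)$.

For large $n$, let $z_n\in K^r$ be the point whose coordinates are the inverses of those of $x(\nu(n))$. This sequence is Zariski dense by Lemma 4.2, and $h(z_n)=O(e^n)$. Since $g(P_i,a_i)>0$ for all $i$, we also have $\|z_n\|\le\exp(-ce^n)$ for some $c>0$.

Finally, put $F(Z)=(\mathbf u_1(1/Z_1),\dots,\mathbf u_r(1/Z_r))$. By the expansion (1), its entries are convergent series with coefficients in $K$. By Theorem 2.1, the entries of the $i$-th block are algebraically independent over $\mathbb C(Z_i)$. The blocks involve different variables, and the natural map $\bigotimes_i\mathbb C[[Z_i]]\to\mathbb C[[Z]]$ is injective. So all the entries of $F$ are algebraically independent over $\mathbb C(Z)$.

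By construction, $Q_n(F(z_n))=0$ for all large $n$. This contradicts Proposition 3.1 with $N_n=e^n$. ∎

Theorem B passes to subfamilies.

**Corollary 4.3.** *Let $(P_i,a_i)$ satisfy the conditions of Theorem B. For each $i$, let $\iota_i\colon(\mathbb C^{n_i},0)\to(\mathrm{Poly}_{d_i}\times\mathbb C,(P_i,a_i))$ be a germ of holomorphic immersion with algebraic Taylor coefficients. Then the Taylor coefficients of positive order of $u\circ\iota_1,\dots,u\circ\iota_r$ are algebraically independent over $\mathbb Q$.*

*Proof.* Composition with $\iota_i$ induces a surjective linear map on $m$-jets without constant term, and this map is defined over $\overline{\mathbb Q}$. The numbers in question are thus the values of linearly independent $\overline{\mathbb Q}$-linear forms at algebraically independent numbers. ∎

### 4.3. Proof of Theorem A

Consider the pairs $(z^2+c_i,c_i)$. They are escaping because $c_i\notin\mathcal M$. The integrable parameters are $0$ and $-2$, and both lie in $\mathcal M$. The point $c_i$ is not precritical, since otherwise $0$ would be periodic.

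Suppose that the pairs of indices $i\ne j$ are related. Lemma 1.2 gives an invariant curve $\Gamma$ dominating both factors. The fibers of its first projection are finite. So any point of $\Gamma$ whose first coordinate is preperiodic also has a preperiodic second coordinate.

Ghioca, Nguyen and Ye [GNY, Theorem 1.4] proved the following: *let $c,c'\notin\{0,-2\}$; if an irreducible curve dominating both factors contains infinitely many preperiodic points of $(z^2+c,z^2+c')$, then $c=c'$.* Hence $c_i=c_j$, which is excluded.

Condition (3) of Theorem B is therefore satisfied. Locally we have $\log\Phi(c)=u(c,c)$, up to a constant. It remains to apply Corollary 4.3 to $\iota_i(t)=(c_i+t,c_i+t)$. ∎

## 5. Stretching rays and proof of Theorem C

Write $P=P_\lambda$. Its critical points are simple, so its critical values extend to holomorphic functions $v_1,\dots,v_{d-1}$ near $\lambda$, with algebraic Taylor coefficients.

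The polynomial $P$ is not integrable, since its critical points escape. The pairs $(P,v_i(\lambda))$ are pairwise unrelated. No $v_i(\lambda)$ is precritical, as otherwise a critical point would be periodic or two critical points would be related. By Corollary 4.3, the Taylor coefficients of positive order of the germs
$$\ell_i(\varepsilon)=u\big(\lambda+\varepsilon,v_i(\lambda+\varepsilon)\big)-u\big(\lambda,v_i(\lambda)\big),\qquad 1\le i\le d-1,$$
are algebraically independent.

By the formula of Przytycki [P], the Lyapunov exponent of $P_{\lambda+\varepsilon}$ is $\log d$ plus the sum of the values of $g$ at the critical points. Up to a constant, it thus equals $d^{-1}\sum_i\operatorname{Re}\ell_i(\varepsilon)$. This proves (1).

We turn to (2). The Jacobian matrix of $\ell=(\ell_1,\dots,\ell_{d-1})$ has algebraically independent entries, so $\ell$ is invertible. Write
$$\ell^{-1}(t)=\Big(\sum_{\beta\ne0}x_{i,\beta}\,t^\beta\Big)_{1\le i\le d-1}.$$
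Inversion is an automorphism, defined over $\mathbb Q$, of the variety of invertible $m$-jets. Hence the numbers $x_{i,\beta}$ are algebraically independent as well.

In Böttcher coordinates, the conjugacy between $P$ and $P_s$ is $w\mapsto w|w|^{s-1}$; see [BH, Chapter II]. Put $g_i=g(P,v_i(\lambda))>0$ and $\mathbf g=(g_1,\dots,g_{d-1})$. Write $P_{1+\tau}=P_{\lambda+\gamma(\tau)}$ for small real $\tau$. Evaluating the conjugacy at a high iterate of each critical value gives $\ell(\gamma(\tau))=\tau\mathbf g$. Therefore
$$\gamma_i(\tau)=\sum_{k\ge1}\gamma_{i,k}\,\tau^k,\qquad \gamma_{i,k}=\sum_{|\beta|=k}x_{i,\beta}\,\mathbf g^\beta.$$

Suppose that the ray lies in an algebraic hypersurface. Then the series $\gamma_1,\dots,\gamma_{d-1}$ are algebraically dependent over some finitely generated subfield $K_0$ of $\mathbb C$, which we may take to contain the $g_i$. So some $\gamma_i$ is algebraic over $K_0(\gamma_j:j\ne i)$. Let $K_1$ be the field generated over $\mathbb Q$ by the $x_{j,\beta}$ with $j\ne i$. The compositum $K_2=K_0K_1$ is countable, and has finite transcendence degree $e$ over $K_1$.

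The series $\gamma_i$ is algebraic over $K_2((\tau))$. It therefore has a finite orbit under the coefficientwise action of $\operatorname{Aut}(\mathbb C/K_2)$. It follows that every $\gamma_{i,k}$ is algebraic over $K_2$.

Let $n_m$ be the number of indices $\beta$ with $1\le|\beta|\le m$. The numbers $\gamma_{i,1},\dots,\gamma_{i,m}$ are independent $K_2$-linear forms in the corresponding $x_{i,\beta}$. So these $x_{i,\beta}$ generate an extension of $K_2$ of transcendence degree at most $n_m-m$. They are algebraically independent over $K_1$, whence $n_m\le e+n_m-m$. This is impossible for $m>e$. ∎

**Remark 5.1.** The polynomials of Theorem C are dense in the shift locus. By Lemma 1.2 and [MS, Theorem 6.24], suitable iterates of two related critical points lie on an invariant curve of the form $y=R(x)$ or $x=R(y)$, with $R$ a non-constant polynomial. Their orbits are then bounded at the same places.

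Parametrize $P$ by its critical points $z_1,\dots,z_{d-1}$, whose sum is zero, and by its constant term. Over any $p$-adic field and for $i\ne j$, there is a non-empty open set of parameters where $z_i$ has a bounded orbit and $z_j$ escapes. To find one, multiply a general configuration of critical points by a large scalar, and choose the constant term so that $z_i$ is fixed. Impose this condition at a different finite place for each pair $i<j$, and conclude by weak approximation over $\mathbb Q(\sqrt{-1})$.

## References

- [AF] B. Adamczewski, C. Faverjon, *Mahler's method in several variables and finite automata*, arXiv:2012.08283.
- [A] J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).
- [BB1] P.-G. Becker, W. Bergweiler, *Transcendency of local conjugacies in complex dynamics and transcendency of their values*, Manuscripta Math. 81 (1993).
- [BB2] P.-G. Becker, W. Bergweiler, *Hypertranscendency of conjugacies in complex dynamics*, Math. Ann. 301 (1995).
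- [BH] B. Branner, J. H. Hubbard, *The iteration of cubic polynomials, Part I*, Acta Math. 160 (1988).
- [C] G. Casale, *Enveloppe galoisienne d'une application rationnelle de $\mathbb P^1$*, Publ. Mat. 50 (2006).
- [DH] A. Douady, J. H. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. d'Orsay, 1984–85.
- [FG] C. Favre, T. Gauthier, *The arithmetic of polynomial dynamical pairs*, arXiv:2004.13801.
- [GN] D. Ghioca, K. D. Nguyen, *Dynamics of split polynomial maps: uniform bounds for periods and applications*, arXiv:1510.05016.
- [GNY] D. Ghioca, K. D. Nguyen, H. Ye, *The dynamical Manin–Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps*, J. Eur. Math. Soc. 21 (2019).
- [JXZ] Z. Ji, J. Xie, G.-R. Zhang, *Rigidity of Lyapunov exponents for polynomials*, arXiv:2603.21179.
- [K] K. K. Kubota, *On the algebraic independence of holomorphic solutions of certain functional equations and their values*, Math. Ann. 227 (1977).
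- [MS] A. Medvedev, T. Scanlon, *Invariant varieties for polynomial dynamical systems*, Ann. of Math. 179 (2014).
- [N1] K. D. Nguyen, *Algebraic independence of local conjugacies and related questions in polynomial dynamics*, arXiv:1310.2329.
- [N2] K. D. Nguyen, *Transcendence of polynomial canonical heights*, Math. Ann. 387 (2023).
- [Ni] Ku. Nishioka, *Algebraic independence of Mahler functions and their values*, Tôhoku Math. J. 48 (1996).
- [P] F. Przytycki, *Hausdorff dimension of harmonic measure on the boundary of an attractive basin for a holomorphic map*, Invent. Math. 80 (1985).
- [S] S. Saleh, *Bialgebraic geometry of Böttcher coordinates*, arXiv:2606.24553.
- [T] T. Töpfer, *Algebraic independence of the values of generalized Mahler functions*, Acta Arith. 70 (1995).
- [X] J. Xie, *Algebraicity criteria, invariant subvarieties and transcendence problems from arithmetic dynamics*, Peking Math. J. 7 (2024).
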